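\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbf C}
\newcommand{\R}{\mathbf R}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\length}{\operatorname{length}}
\newcommand{\tb}{\operatorname{tb}}
\newcommand{\rot}{\operatorname{rot}}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\title{Closed surfaces in $\C^2$ which bound no holomorphic curve}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{holomorphic curves, polynomial hull, isoperimetric inequality, exact Lagrangian surfaces}
\subjclass[2020]{32E20, 32V40, 53D12}

\begin{document}

\begin{abstract}
Every closed surface other than the sphere, the projective plane and the torus has an open set of embeddings in $\C^2$ to which no holomorphic curve is attached. These embeddings satisfy a linear isoperimetric inequality in which the boundary lying on the surface does not count.
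\end{abstract}

\maketitle

\section{Introduction}

Let $S\subset\C^2$ be a closed connected smooth surface. It is never polynomially convex \cite{St}, and the classical way of accounting for its hull is to attach holomorphic curves to it. When $S$ is totally real such curves are under control: their area bounds the length of their boundary. This is the reverse isoperimetric inequality of Groman and Solomon \cite{GS}, in the form given by Duval \cite{Du}. A harder question is whether there are any curves at all.

Discs are attached to $S$ near every elliptic complex point (Bishop \cite{Bi}), and also when $S$ is Lagrangian (Gromov \cite{Gr}). When $S$ is totally real, Alexander \cite{A1} found a bounded disc whose boundary lies in $S$ except for one point. He also found a totally real torus which bounds no disc, but which still bounds an annulus \cite{A2}. Duval and Gayet \cite{DG} start from the hope that Riemann surfaces of arbitrary topology explain the hull of a surface. We show that this hope fails for all but three topological types, and that it fails in a stable way.

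\begin{theorem}
Let $M$ be a closed connected surface other than the sphere, the projective plane and the torus. There is a nonempty $C^\infty$-open set of embeddings of $M$ in $\C^2$ whose images $S$ have the following properties.

a) Every positive closed $(1,1)$-current on $\C^2\setminus S$ with bounded support vanishes. In particular no compact Riemann surface has its boundary in $S$, and $\C^2\setminus S$ contains no bounded closed analytic curve.

b) For every ball $B$ there is a constant $A$ such that every compact holomorphic curve $C\subset B$ satisfies
$$\area(C)\le A\ \length(\partial C\setminus S).$$
In particular a bounded holomorphic disc which is smooth up to the boundary except at one point, and has the rest of its boundary in $S$, is constant.
\end{theorem}

So the hulls of these surfaces are explained neither by curves, nor by closed currents, nor by discs of Alexander's type. As the set of embeddings is open, it contains real analytic ones. The inequality in b) goes in the direction opposite to that of \cite{GS,Du}.

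For orientable surfaces the theorem is sharp. Indeed a generic sphere or torus either has an elliptic point or is totally real \cite{Bi}, and then Bishop's or Alexander's discs violate b). Our surfaces have finitely many complex points, all hyperbolic, $2g-2$ of them in genus $g$. Thus we do not decide whether a totally real torus always bounds a compact Riemann surface, which is the case singled out in \cite{DG}. Nor do we treat the projective plane.

Smooth surfaces whose hull is not explained by curves were known in $\C^3$ (Izzo and Stout \cite{IS}, see also \cite{Gu}). They cannot be stable, since a generic surface in $\C^3$ is polynomially convex \cite{FR}. In $\C^2$ we know of no earlier example, stable or not.

The idea is to find a plurisubharmonic function $\varphi$ such that $d^c\varphi$ is exact on $S$. By Stokes' theorem $dd^c\varphi$ then vanishes on every curve with boundary in $S$. Gromov's theorem prevents $\varphi$ from being strictly plurisubharmonic everywhere, but a hyperbolic complex point allows it to degenerate. The model is the surface $H=(w=\bar z^2)$, together with
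$$|z|^4+|w|^2=|w-\bar z^2|^2+2\re(z^2w).$$
The first term on the right takes over the part played by the squared distance to $S$ in \cite{Du}, and the second is pluriharmonic. Symplectically $H$ is a Lagrangian cone, the open Whitney umbrella of Givental \cite{Gi}. So we need closed exact Lagrangian surfaces with umbrellas.

Several ingredients are borrowed. The passage between umbrellas and hyperbolic points is due to Nemirovski and Siegel \cite{NS}, who used it to study rational convexity. The link between exactness and positive currents comes from Duval and Sibony \cite{DS}. Exact Lagrangian caps were discovered by Eliashberg and Murphy \cite{EM} in higher dimension and by Lin \cite{Li} in $\C^2$, and Dimitroglou Rizell \cite{DR} observed that Stokes' theorem keeps holomorphic discs away from them. Orientable exact surfaces with umbrellas can be extracted from Lin's work. We give a direct construction which reaches all the surfaces of the theorem. We then build potentials which survive a perturbation of $S$ and which control currents up to the complex points.

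\section{Proof of the theorem}

We write $Z=(z,w)$, $d^cg=-dg\circ i$ and $\omega=dd^c|Z|^2$, and abbreviate plurisubharmonic to psh. A $1$-form defined on a surface outside finitely many points is called exact if it is the differential there of a continuous function on the surface. In b), a compact holomorphic curve is a holomorphic map from a compact Riemann surface with piecewise smooth boundary, smooth up to the boundary. Areas and lengths are counted with multiplicity. Everything follows from

\begin{lemma}
There is a nonempty open set of embeddings of $M$ whose images $S$ have a finite set $P$ of complex points and admit three continuous functions, smooth outside $P$, as follows.
\begin{enumerate}
\item A function $\rho\ge0$ near $S$, vanishing exactly on $S$. Outside $P$ it is strictly psh and its Hessian is nondegenerate transversally to $S$.
\item A function $\varphi$ on $\C^2$, strictly psh outside $P$, such that $d^c\varphi|_S$ is exact and $\varphi-\rho$ is pluriharmonic near $P$.
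\item A locally Lipschitz function $\psi$ on $\C^2$ such that $d^c\psi|_S$ is exact and $dd^c\psi\ge c\,\omega$ outside $P$, for some $c>0$.
\end{enumerate}
\end{lemma}

We first deduce the theorem, beginning with a). Let $T$ be a positive closed current on $\C^2\setminus S$ with bounded support. Fix a smooth nondecreasing function $\chi$, equal to $0$ near $0$ and to $1$ on $[1,\infty)$. For small $s>0$ put $\chi_s=\chi(\rho/s)$ near $S$ and $\chi_s=1$ elsewhere. Note that $d\chi_s\wedge d^c\rho\ge0$.

As in \cite{Du}, Stokes' theorem bounds the mass of $T$ near $S$. Let $\gamma\geq 0$ be a cut-off function equal to $1$ near $S$ and supported where $\rho$ is defined. Then for small $s$
$$\langle T,\chi_s\gamma\,dd^c\rho\rangle=-\langle T,\gamma\,d\chi_s\wedge d^c\rho\rangle-\langle T,d\gamma\wedge d^c\rho\rangle\le-\langle T,d\gamma\wedge d^c\rho\rangle .$$
The right hand side does not depend on $s$. So $T$ has finite mass outside any neighborhood of $P$.

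Near a point of $P$ we have $d^c\varphi=d^c\rho+dF$, where $F$ is a conjugate of $\varphi-\rho$. Since $d\rho$ vanishes on $S$, the primitive of $d^c\varphi|_S$ is equal there to $F$, up to a constant which we add to $F$. We extend this primitive to a smooth function $F$ on $\C^2$, choosing its normal derivatives so that $d^c\varphi-dF$ vanishes at every point of $S\setminus P$. Then
$$d^c\varphi-dF=\beta\,d^c\rho+\alpha,$$
where $\beta\ge0$ is a cut-off function equal to $1$ near $P$, and $\alpha$ is a smooth form which vanishes near $P$ and at the points of $S$. Hence
$$\langle T,\chi_s\,dd^c\varphi\rangle=-\langle T,\beta\,d\chi_s\wedge d^c\rho\rangle-\langle T,d\chi_s\wedge\alpha\rangle\le-\langle T,d\chi_s\wedge\alpha\rangle.$$
On the intersection of $(0<\rho\le s)$ with the support of $\alpha$ we have $|d\chi_s|=O(1/\sqrt s)$ and $|\alpha|=O(\sqrt s)$. The mass of $T$ on this set tends to $0$ with $s$. Therefore $\langle T,dd^c\varphi\rangle=0$, and $T=0$ because $\varphi$ is strictly psh outside $S$.

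This applies to the current of integration on a bounded closed analytic curve of $\C^2\setminus S$. It also applies to a nonconstant holomorphic map $f$ from a compact bordered Riemann surface, continuous up to the boundary and sending it into $S$. Indeed the image of $f$ is not contained in $S$, and $f$ is proper over $\C^2\setminus S$, so it defines a nonzero closed current there. This proves a).

We turn to b). The continuous function $\psi-c|Z|^2$ is psh outside a finite set, hence everywhere. So the regularizations $\psi_\epsilon$ of $\psi$ by convolution satisfy $dd^c\psi_\epsilon\ge c\,\omega$. Their gradients are uniformly bounded on $B$ and converge to that of $\psi$ outside $P$. The primitive of $d^c\psi|_S$ is Lipschitz, and we extend it to a Lipschitz function $G$ on $\C^2$. If $f$ parametrizes $C$, Stokes' theorem gives
$$c\int_C\omega\le\int_{\partial C}\bigl(d^c\psi_\epsilon(f')-(G\circ f)'\bigr),$$
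where the derivatives are taken along the boundary. The integrand is bounded by a constant times $|f'|$. At almost every point where $f\in S$, either $f'=0$, or $f\notin P$ and $f'$ is tangent to $S$. In both cases the integrand tends to $0$ with $\epsilon$. The inequality follows by dominated convergence.

Finally let $f$ be a bounded holomorphic map on the upper half plane, smooth up to $\R$, with $f(\R)\subset S$. Let $a(r)$ be the area of the image of the half disc of radius $r$, and $l(r)$ the length of the image of the half circle. By b) and the Cauchy--Schwarz inequality, $a^2\le A^2l^2\le\pi A^2ra'$. If $a$ did not vanish identically, $-1/a$ would grow at least like a positive multiple of $\log r$, which is absurd. So $f$ is constant and the theorem is proved.

\medskip

Lemma 1 rests on a statement of symplectic geometry. Consider the cone
$$K=\bigl(z^2w\ge0,\ |z|^2=2|w|^2\bigr)=\{(\sqrt2\,re^{i\theta},re^{-2i\theta}):r\ge0,\ \theta\in\R\}.$$
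It is a topological plane on which $d^c|Z|^2$ vanishes. An \emph{umbrella} is a singular point of a Lagrangian surface which is symplectically equivalent to the vertex of $K$.

\begin{lemma}
There is a topological embedding of $M$ in $\C^2$ whose image $L$ is smooth outside a finite set, coincides with $p+K$ near each point $p$ of this set, and is such that $d^c|Z|^2$ is exact on $L$.
\end{lemma}

\noindent{\bf Proof of Lemma 1.} We smooth the umbrellas of $L$, and then perturb the resulting surface.

\medskip

\noindent\emph{The model functions.} Homogeneity refers to the dilations $(z,w)\mapsto(sz,s^2w)$, $s>0$, which preserve $H=(w=\bar z^2)$. Put
$$N=|z|^4+|w|^2,\qquad h=\frac{|z|^2(|z|^4-|w|^2)^2}{N^{3/2}},\qquad\Phi=N+\delta h,\qquad\Psi=\frac{\Phi}{\sqrt N}.$$
The functions $\Phi$ and $\Psi$ depend only on $|z|$ and $|w|$, and are homogeneous of degrees $4$ and $2$. For small $\delta>0$ they are strictly psh outside $0$. Indeed $N$ and $\sqrt N$ are psh, and their Levi forms are positive except in the direction $\partial/\partial z$ along $(z=0)$. There $h$ and $h/\sqrt N$ have positive Levi form in this direction. We conclude by compactness of $(N=1)$ and homogeneity. Fix such a $\delta$. Then
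$$\Phi=2\re(z^2w)+\rho_0,\qquad\rho_0=|w-\bar z^2|^2+\delta h.$$
The function $\rho_0\ge0$ vanishes exactly on $H$. Outside $0$ it is strictly psh and nondegenerate transversally to $H$. Similarly, on the open set $(\re(z^2w)>0)$, which contains $H\setminus0$, we write
$$\Psi=\re\sqrt{2z^2w}+R .$$
As $N\ge2|z^2w|$, the function $R$ is nonnegative. It vanishes on $H\setminus 0$, hence so does $dR$.

\medskip

\noindent\emph{Smoothing the umbrellas.} Take a singular point of $L$ as origin. This changes the potential $|Z|^2$ only by an affine function, whose $d^c$ is exact. In a small ball where $L=K$, let $u$ be a regularized maximum of $|Z|^2$ and $\epsilon(1+\Phi)$. For small $\epsilon$ it is equal to $\epsilon(1+\Phi)$ near $0$ and to $|Z|^2$ near the boundary, and we extend it by $|Z|^2$. It is strictly psh outside $0$ and depends only on $|z|$ and $|w|$. So it is a strictly convex function of $s_1=\log|z|$ and $s_2=\log|w|$. On each line $2s_1+s_2=\text{const}$ it is proper and has a unique critical point, which depends smoothly on the line. Hence
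$$K'=\Bigl(z^2w>0,\ \frac{\partial u}{\partial s_1}=2\frac{\partial u}{\partial s_2}\Bigr)\cup\{0\}$$
is smooth outside $0$, where it is parametrized by $z^2w$ and $\arg z$. On $(z^2w>0)$ we have
$$d^cu=\Bigl(\frac{\partial u}{\partial s_1}-2\frac{\partial u}{\partial s_2}\Bigr)d\arg z,$$
so $d^cu$ vanishes on $K'$. In particular $K'\setminus0$ is Lagrangian for $dd^cu$, hence totally real. By uniqueness of the critical point, $K'$ coincides with $K$ outside a compact part of the ball, and with $H$ near $0$.

At each singular point we replace $K$ by $K'$ and $|Z|^2$ by $u$. We obtain a smooth surface $S_0$, diffeomorphic to $M$, and a function $\varphi_0$ such that $d^c\varphi_0|_{S_0}$ is exact. The complex points of $S_0$ are the former umbrellas. Near each of them $S_0=H$, and $\varphi_0$ is the sum of $\epsilon\Phi$ and an affine function. Away from them $\varphi_0$ is strictly psh, and it is equal to $|Z|^2$ near infinity.

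\medskip

\noindent\emph{Correcting a $1$-form.} Let $\eta$ be a $1$-form with compact support in the totally real part of a surface $S$. Near this support, $(x,v)\mapsto x+iv$ identifies a neighborhood of the zero section of $TS$ with a neighborhood of $S$. Let $g_\eta(x+iv)$ be $\eta_x(v)$ times a cut-off function of $|v|$. Then $g_\eta$ is supported near the support of $\eta$, and
$$d^cg_\eta|_S=-\eta .$$
Moreover $g_\eta$ is $C^\infty$-small when $\eta$ is. This is uniform for $S$ close to $S_0$, provided the support of $\eta$ stays at a fixed distance from the complex points.

\medskip

\noindent\emph{The functions $\rho$ and $\varphi$.} Let $S$ be $C^\infty$-close to $S_0$. Near a complex point of $S_0$ it is the graph of a function $f$ close to $\bar z^2$, and its complex points are the zeros of $\partial f/\partial\bar z$. There is exactly one, and $S$ is totally real away from the points found in this way. After a complex affine change of coordinates close to the identity,
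$$S=(w=\bar z^2+e(z)),\qquad e(0)=0,\quad de(0)=0,$$
where $e$ is $C^\infty$-small on a fixed disc. The map $\tau(z,w)=(z,w-e(z))$ sends $S$ to $H$. Its conjugate by a dilation is
$$\tau_s(z,w)=(z,w-s^{-2}e(sz)).$$
The main point is that $\tau_s$ is $C^2$-close to the identity near $(N=1)$, \emph{uniformly} for $0<s\le s_0$, where $s_0$ is fixed. Hence $\rho_0\circ\tau_s$ is strictly psh on $(N=1)$ for all these $s$. By homogeneity $\rho_0\circ\tau$ is strictly psh on the fixed punctured neighborhood $(0<N\le s_0^4)$.

Put $\rho=\epsilon\rho_0\circ\tau$ near the complex points, and glue it to the squared distance to $S$ by a partition of unity. A nonnegative function which vanishes on a totally real surface and is nondegenerate transversally is strictly psh near it \cite{Du}. So $\rho$ satisfies (1) on a small neighborhood of $S$.

Next, near each complex point, replace the term $\epsilon\Phi$ in $\varphi_0$ by $2\epsilon\re(z^2w)+\epsilon\rho_0\circ\tau$, written in the new coordinates. The two are $C^\infty$-close on a fixed shell around the point, where we glue them by a cut-off function. The resulting function $\varphi_1$ is strictly psh outside $P$. It is $C^\infty$-close to $\varphi_0$ outside small fixed neighborhoods of the complex points. In these neighborhoods $d^c\varphi_1|_S$ is exact, with a primitive which is close to that of $d^c\varphi_0|_{S_0}$. Gluing this local primitive to the primitive on $S_0$, transported to $S$, we get
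$$d^c\varphi_1|_S=dF_1+\eta,$$
where $\eta$ is $C^\infty$-small and vanishes on fixed neighborhoods of the complex points. Then $\varphi=\varphi_1+g_\eta$ satisfies (2).

\medskip

\noindent\emph{The function $\psi$.} Fix a cut-off function $\kappa$ on $\C^2\setminus0$, homogeneous of degree $0$, supported in $(\re(z^2w)>0)$ and equal to $1$ near $H\setminus0$. Near a complex point of $S$, in the same coordinates as above, put
$$\Psi_S=\Psi+\kappa\,(R\circ\tau-R).$$
Then $s^{-2}\Psi_S(sz,s^2w)=\Psi+\kappa\,(R\circ\tau_s-R)$ is $C^2$-close to $\Psi$ near $(N=1)$, uniformly in $s$. Scaling back, we find that the gradient of $\Psi_S$ is bounded, and that its Levi form is at least a positive constant times $|dz|^2+|dw|^2/\sqrt N$. So $dd^c\Psi_S$ dominates a multiple of $\omega$. Near $S\setminus0$ we have $\Psi_S=\re\sqrt{2z^2w}+R\circ\tau$, whence $d^c\Psi_S|_S=d\im\sqrt{2z^2w}$.

Let $\beta$ be a cut-off function equal to $1$ near $P$ and supported where $\Psi_S$ is defined. The form $\eta'=d^c(\beta\Psi_S)|_S-d(\beta\im\sqrt{2z^2w})$ on $S$ vanishes near $P$. For small $\epsilon'>0$, the function $\psi=\varphi+\epsilon'(\beta\Psi_S+g_{\eta'})$ satisfies (3). \qed

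\medskip

\noindent{\bf Proof of Lemma 2.} We assemble $L$ from Lagrangian cobordisms. The symplectization of a contact $3$-manifold $(Y,\alpha)$ is $(0,\infty)\times Y$ with the form $d(t\alpha)$. By a \emph{cobordism} from a Legendrian link $\Lambda$ to a Legendrian link $\Lambda'$ we mean a Lagrangian surface in the symplectization, with finitely many umbrellas, which is the cylinder over $\Lambda$ for small $t$, the cylinder over $\Lambda'$ for large $t$, and is compact in between. We also require that $t\alpha$ have a primitive on it which is constant on each of the two ends. Cobordisms can be stacked.

In a Darboux ball we describe links by their fronts. The \emph{saucer} is the front with two cusps and no crossing. A \emph{swallowtail} is what the first Reidemeister move adds to a strand: two cusps joined by a base, and two branches which cross and run in the same direction. A \emph{stabilization} adds a zigzag. It lowers the Thurston--Bennequin invariant $\tb$ by $1$ and changes the rotation number $\rot$ by $\pm1$, the sign being that of the stabilization. To \emph{pinch} two adjacent strands of a front is to cut them and close the ends by two cusps facing each other. We use the following known facts.

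\begin{enumerate}
\item[(i)] A Legendrian isotopy gives a cobordism made of annuli. The saucer bounds a disc, that is, a cobordism from the empty link. If $\Lambda$ is a pinch of $\Lambda'$, there is a cobordism from $\Lambda$ to $\Lambda'$ with a single saddle, which respects the orientations when the two strands run in opposite directions. These cobordisms have no umbrellas \cite[\S6]{EHK}.
\item[(ii)] A topologically trivial Legendrian knot in the standard $\R^3$ or $S^3$ is determined up to isotopy by $\tb$ and $\rot$, and is an iterated stabilization of the saucer \cite{EF}.
\item[(iii)] An oriented Legendrian link in the standard $S^3$, made of an unknot and a cable of this unknot, is determined up to isotopy by its oriented link type and by $\tb$ and $\rot$ of its components \cite{DiG}.
\end{enumerate}

They provide three moves. Each of them can be made in a small ball around a point of a knot $\Lambda$.

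\medskip

\noindent\emph{Move A. There is an annulus with one umbrella from $\Lambda$ to either stabilization of $\Lambda$.}

The link $K\cap S^3$ is a Legendrian curve of type $(1,-2)$ on a torus transverse to the contact structure. So it is an unknot with $\tb=-2$, and by (ii) it is a stabilized saucer. A small Hamiltonian diffeomorphism with compact support, equal to a generic translation near $0$, pushes $K$ off a closed ray issued from $0$. The complement of this ray is the symplectization of $S^3$ minus a point, that is, of a Darboux ball. Therefore a stabilized saucer bounds a disc with one umbrella over any Darboux ball containing it.

Now draw the stabilization of $\Lambda$ with a swallowtail, and slide the zigzag next to one of the cusps of the swallowtail. A pinch cuts off this cusp together with the zigzag. It leaves $\Lambda$ and a small stabilized saucer, which we fill with the disc.

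By (i), (ii) and this move, every Legendrian unknot in a Darboux ball bounds a disc with umbrellas.

\medskip

\noindent\emph{Move B. There is a twice punctured torus to $\Lambda$ from its double stabilization with opposite signs.}

Add a swallowtail to $\Lambda$ and pinch off one of its cusps. This leaves $\Lambda$ and a small oriented saucer. Bring the saucer just below or just above a strand of $\Lambda$, so that the two neighboring strands run in opposite directions, and pinch them. The result is $\Lambda$ with one zigzag going down and one going up.

\medskip

\noindent\emph{Move C. There is a twice punctured projective plane to $\Lambda$ from a knot $\Lambda'$, smoothly isotopic to $\Lambda$ within the ball, with $\tb(\Lambda')=\tb(\Lambda)-3$ and $\rot(\Lambda')=\rot(\Lambda)\pm1$.}

Add a swallowtail to $\Lambda$ and pinch its two branches next to their crossing. As they run in the same direction, the result is still a knot. In the ball it is an arc with a single crossing, hence an unknotted arc. This crossing is negative, and there are four cusps, three of them traversed in the same vertical direction. This gives $\tb$ and $\rot$.

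\medskip

\noindent\emph{The orientable case.} Let $M$ have genus $m+1$, with $m\ge1$. We work in $J^1(S^1)$, with coordinates $(\theta,p,u)$ and contact form $\alpha=du-p\,d\theta$. Put $\Lambda_c=(p=0,\ u=c)$ and $Y=J^1(S^1)\setminus\Lambda_0$. Let $\Lambda_{\pm1}'$ be obtained from $\Lambda_{\pm1}$ by $m$ stabilizations of each sign, made within $(|u\mp1|<1/2)$.

\emph{We claim that $\Lambda'_{-1}$ and $\Lambda'_1$ are Legendrian isotopic in $Y$.} Indeed one stabilization of $\Lambda_{-1}$ can be drawn as a saw tooth. This front climbs slowly once around the circle, and loses the height gained in a single zigzag with a steep middle branch. Its slope $p$ is positive everywhere. The other stabilizations can be made inside $(p>0)$. A knot contained in $(p>0)$ can be translated in the direction $u$ without meeting $\Lambda_0$. This proves the claim.

Stack $2m$ moves A, this isotopy, and $m$ moves B. We obtain an orientable cobordism $W$ of genus $m$ from $\Lambda_{-1}$ to $\Lambda_1$. It lies over $Y$, so it is disjoint from the cylinder over $\Lambda_0$.

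Putting $q=tp$, we identify the symplectization of $J^1(S^1)$ with the part $(t>0)$ of $T^*S^1\times\R^2$, with coordinates $(\theta,q,t,u)$. The Liouville form of this space is
$$\lambda=q\,d\theta+u\,dt=d(tu)-t\alpha .$$
The change of sign is harmless, as $K$ is invariant under complex conjugation. The cylinder over $\Lambda_c$ becomes the product of the zero section $S^1$ by the line $(u=c)$. Truncate $W$ and the cylinder over $\Lambda_0$ to a slab $(t_0\le t\le t_1)$, outside which $W$ is cylindrical. Close them up by the products of $S^1$ with two embedded arcs of the plane $\R^2$. The first lies in $(t\ge t_1)$ and goes from $(t_1,0)$ to $(t_1,1)$. The second lies in $(t\le t_0)$ and goes from $(t_0,-1)$ to $(t_0,0)$. We get an embedded Lagrangian surface $L$ of genus $m+1$ with $2m$ umbrellas. It is shaped like Alexander's torus over a figure eight \cite{A2}, with $W$ in place of one of the two sheets at the crossing.

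The form $\lambda$ is exact on each of the four pieces. So there remains one period, along a loop which runs through all of them. The two arcs turn in opposite directions, and the areas they enclose enter this period with opposite signs. As each area can be increased at will, we can make the period vanish. Then $L$ is exact.

It remains to put $L$ in $\C^2$. Take an embedded loop in $\C^2$ along which $d^c|Z|^2$ has integral $0$. By the isotropic neighborhood theorem, a neighborhood of it is symplectomorphic to a neighborhood of $S^1\times\{0\}$ in $T^*S^1\times\R^2$, and the two Liouville forms differ by an exact form. For small $s$, the scaling $(q,t,u)\mapsto(s^2q,st,su)$ brings $L$ into this neighborhood. It preserves exactness and umbrellas.

\medskip

\noindent\emph{The nonorientable case.} Let $M$ be the connected sum of $k+1$ projective planes, with $k\ge1$. We work in $\C^2\setminus0$, the symplectization of $S^3$. Let $\Lambda$ be a Legendrian unknot with $\tb=-2$, so that $\rot(\Lambda)=\pm1$. Identify a neighborhood of it with a neighborhood of $\Lambda_0$ in $J^1(S^1)$, and let $\Lambda^+$ correspond to $\Lambda_c$, for small $c>0$. In the coordinates above, the product of $S^1$ with an arc in $(t\ge t_1,\ 0\le u\le c)$ is a Lagrangian annulus which joins the cylinders over $\Lambda$ and $\Lambda^+$ from above.

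It is enough to find a cobordism from the empty link to $\Lambda\cup\Lambda^+$ with two components: a disc bounded by $\Lambda$, and a copy of $M$ minus a disc bounded by $\Lambda^+$. Its union with the annulus will be homeomorphic to $M$. It will be exact, since the annulus joins different components and creates no new period.

By $k$ moves C, we reduce to the following problem. We are given a knot $\Lambda'$ such that $\Lambda\cup\Lambda'$ has the oriented link type of $\Lambda\cup\Lambda^+$, and
$$\tb(\Lambda')=-2-3k,\qquad|\rot(\Lambda')|\le k+1\le 3k-1.$$
We have to fill $\Lambda$ by a disc and $\Lambda'$ by a disjoint M\"obius band, both with umbrellas.

Take a saucer $U$ and a small saucer $V$ forming a meridian of $U$. In a thin neighborhood of $U$, draw two vertical translates of its front, and insert one crossing between two parallel strands. The two translates have linking number $-1$ and the new crossing is positive. So we obtain a knot $U'$ which is the $(2,-1)$ cable of $U$, with $\tb=-3$ and $\rot=0$. On the torus separating $U$ from $V$, the curve $U'$ runs, with a suitable orientation, once along $V$ and $-2$ times around it. Thus $V\cup U'$ is an unknot together with its push-off of framing $-2$. This is the link type of $\Lambda\cup\Lambda'$.

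Stabilize $V$ once and $U'$ exactly $3k-1$ times. The signs can be chosen so as to reach the invariants of $\Lambda$ and $\Lambda'$; the parities agree because $\tb+\rot$ is always odd. By (iii) the resulting link is isotopic to $\Lambda\cup\Lambda'$. So, by move A, it is enough to fill $V$ by a disc and $U'$ by a disjoint M\"obius band.

The knot $U'$ is the boundary of a thin smooth M\"obius band with core $U$. Pinching two of its parallel strands cuts this band across. The result is an unknot lying in a thin neighborhood of an arc of $U$, and it can be shrunk along $U$ into a small ball far from $V$. This unknot and $V$ bound discs with umbrellas over two disjoint Darboux balls. The saddle of the pinch turns the first disc into the M\"obius band we need.

\medskip

In both cases we have an exact Lagrangian surface with umbrellas in $\C^2$, homeomorphic to $M$. A germ of symplectomorphism fixing a point is the germ of a Hamiltonian diffeomorphism supported in an arbitrarily small ball. Applying this at each umbrella $p$, we can arrange that $L=p+K$ near $p$, and exactness is preserved. \qed

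\end{document}
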